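\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{setting}[thm]{Setting}
\newtheorem{mthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HHH}{\mathrm{H}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\flux}{\widetilde{\mathrm{Flux}}}
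\newcommand{\AAA}{\mathcal{A}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\bb}{\mathfrak{b}}

\begin{document}

\title[Intersection form and symplectic quasi-state]{Intersection form and symplectic quasi-state on a fake projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a nonlinear symplectic quasi-state on every fake projective plane. It is invariant under all symplectomorphisms, it vanishes on functions with displaceable support, and it is multiplicative on Poisson commuting functions. Entov and Polterovich asked whether a closed symplectically aspherical manifold of dimension greater than two can carry a nonlinear symplectic quasi-state. Our result answers this affirmatively; the particular case of the four-torus remains open. The construction starts from the spectral invariant of a generator of the second homology. We show that the intersection form controls this invariant on commuting flows up to a bounded error, and we remove the error by a limit formula. This resembles the scheme by which Kawasaki, Kimura, Maruyama, Matsushita and Mimura obtained a constraint on commuting symplectomorphisms from Shelukhin's quasimorphism.
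\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation of our results: quasi-states in the absence of holomorphic spheres}

We begin with the object of study. Let $(M,\omega)$ be a closed connected symplectic manifold. Two smooth functions on $M$ are said to \emph{commute} if their Poisson bracket is identically zero. A smooth map $\Phi\colon M\to\RR^m$ is \emph{involutive} if its components commute pairwise.

\begin{defn}[{see \cite{EP06,PR}}]\label{defn=qs}
A \emph{symplectic quasi-state} is a functional $\zeta\colon C(M)\to\RR$ with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\zeta(1)=1$.
\item $\zeta(F)\leq\zeta(G)$ whenever $F\leq G$.
\item $\zeta$ is linear on every linear subspace of $C^\infty(M)$ whose elements commute pairwise.
\end{enumerate}
\end{defn}

Integration against a probability measure is an example, and the problem is to find nonlinear ones. There have been two sources. On surfaces, every topological quasi-state in the sense of Aarnes \cite{Aar} is symplectic \cite{EP06}. In higher dimensions, Entov and Polterovich \cite{EP03,EP06,EP08} obtained examples from summands of quantum homology that are fields. If $\omega$ vanishes on $\pi_2(M)$, then quantum homology is the classical intersection ring, and there is no such summand. This leads to the following question.

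\begin{ques}[Entov--Polterovich \cite{EP08}; see \cite{Dic}]\label{ques=EP}
Is there a closed symplectic manifold of dimension greater than two, with $[\omega]|_{\pi_2(M)}=0$, that carries a nonlinear symplectic quasi-state? Is the standard four-torus an example?
\end{ques}

Recent progress has been on the negative side. Dickstein and Zapolsky \cite{DZ} proved that a topological construction of Aarnes yields no nonlinear symplectic quasi-state in dimension at least four. Dickstein \cite{Dic} proved that certain irrational four-tori carry no symplectic quasi-state satisfying the Poisson bracket inequality. The latter paper, from November 2026, records Question~\ref{ques=EP} as open.

Our approach has a parallel in the following theorem about Shelukhin's quasimorphism $\mu_{\mathrm{Sh}}$ \cite{She}. We write $s\sim_C t$ for $|s-t|\leq C$.

\begin{thm}[Kawasaki--Kimura--Maruyama--Matsushita--Mimura \cite{KKMMM}]\label{thm=KKMMM}
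Let $D$ be the defect of $\mu_{\mathrm{Sh}}$. There is an alternating bilinear form $\bb$ on $\HHH^1(M;\RR)$ such that
\[
\mu_{\mathrm{Sh}}([f,g])\sim_{D}\bb(\flux(f),\flux(g))
\]
for all $f,g$ in the universal cover of $\Symp_0(M,\omega)$. Hence
\[
\bb(\flux(f),\flux(g))=\lim_{k\to\infty}\frac{\mu_{\mathrm{Sh}}([f^k,g])}{k},
\]
and this number is zero if $f$ and $g$ commute.
\end{thm}

Here a bilinear form on cohomology governs a non-additive invariant up to a bounded error. Passing to high powers erases the error and leaves an exact constraint on commuting pairs. Our argument shows a pattern similar to that of \cite{KKMMM}, one degree higher. The intersection form on $\HHH_2(M;\QQ)$ corresponds to $\bb$, and a spectral invariant to $\mu_{\mathrm{Sh}}$. When the intersection form has rank one, the resulting constraint is strong enough to single out one fiber of every involutive map. Table~\ref{table=qs} places the outcome next to the earlier constructions.

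\begin{table}[h]
\caption{constructions of nonlinear symplectic quasi-states}\label{table=qs}
\begin{tabular}{c||c|c|c}
$M$ & surface & \begin{tabular}{c}quantum homology\\ has a field summand\end{tabular} & \begin{tabular}{c}fake projective\\ plane\end{tabular}\\ \hline
input & topology & idempotent & intersection form\\ \hline
reference & \cite{Aar,EP06} & \cite{EP06,EP08} & Theorem~\ref{mthm=qs}
\end{tabular}
\end{table}

\subsection{Main result 1: a nonlinear quasi-state on an aspherical four-manifold}

A \emph{fake projective plane} is a smooth compact complex surface that has the Betti numbers of $\CC P^2$ but is not isomorphic to it. Mumford \cite{Mum} found the first example, and the classification is due to Prasad--Yeung \cite{PY} and Cartwright--Steger \cite{CS}. By Yau's theorem \cite{Yau}, such a surface is a quotient $\BB/\Gamma$ of the complex hyperbolic plane $\BB$ by a torsion-free cocompact lattice $\Gamma<\mathrm{PU}(2,1)$. In particular $\pi_2=0$. We always equip it with the complex hyperbolic K\"ahler form.

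\begin{mthm}[existence of a nonlinear symplectic quasi-state]\label{mthm=qs}
Every fake projective plane $(M,\omega)$ carries a nonlinear symplectic quasi-state $\zeta$. It has the following additional properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\zeta(F\circ\psi)=\zeta(F)$ for every symplectomorphism $\psi$ of $M$.
\item $\zeta(F)=0$ if $\supp(F)$ is displaced by some symplectomorphism.
\item $\zeta(FG)=\zeta(F)\zeta(G)$ for all commuting $F,G\in C^\infty(M)$.
\end{enumerate}
\end{mthm}

Thus the first part of Question~\ref{ques=EP} has an affirmative answer. We do not settle the case of the four-torus; see Remark~\ref{rem=torus}.

\subsection{Main result 2: the intersection form controls commuting flows}

For a fake projective plane $M$, fix a generator $\alpha$ of $\HHH_2(M;\QQ)\cong\QQ$. For $H\in C^\infty(M)$, let
\[
c(H)=c(\alpha,H)
\]
be the spectral invariant recalled in Subsection~\ref{subsec=spectral}. Since the intersection form pairs $\alpha$ with itself, we have $c(H)+c(\tau-H)=\tau$ for every constant $\tau$. The next theorem says that this identity survives, up to a bounded error, arbitrarily large changes near finitely many regular fibers.

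\begin{mthm}[commuting flows up to a bounded error]\label{mthm=bounded}
Let $(M,\omega)$ be a fake projective plane, let $\Phi\colon M\to\RR^2$ be involutive, and let $Y$ be a finite set of regular values of $\Phi$. Then there exist an open set $D\supset Y$ and a constant $C\geq0$ such that
\[
c(u\circ\Phi)+c(v\circ\Phi)\sim_C\tau
\]
for all $\tau\in\RR$ and $u,v\in C^\infty(\RR^2)$ that satisfy $u+v=\tau$ on $\Phi(M)\setminus D$.
\end{mthm}

The constant does not depend on $u$, $v$ or $\tau$, so the error disappears on high powers of the flows. Fix a nonprincipal ultrafilter $\UU$ on $\NN$, and define $z\colon C^\infty(M)\to\RR$ by the \emph{limit formula}
\begin{equation}\label{eq=limit}
z(H)=\lim_{k\to\UU}\frac{c(kH)}{k}.
\end{equation}
Under the hypotheses of Theorem~\ref{mthm=bounded}, we then have $z(u\circ\Phi)+z(v\circ\Phi)=\tau$ exactly.

\subsection{Main result 3: the explicit description of $\zeta$}

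We do not claim that $z$ is a quasi-state. We use it instead to decide which subsets of $M$ are large.

\begin{defn}[large set]\label{defn=large}
A compact set $K\subset M$ is \emph{large} if $z(H)\geq\frac12$ for every smooth function $H\colon M\to[0,1]$ that equals $1$ on $K$.
\end{defn}

\begin{mthm}[the large fiber]\label{mthm=fiber}
Let $(M,\omega)$ be a fake projective plane.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Any two large sets intersect, and symplectomorphisms map large sets to large sets.
\item Every involutive map $\Phi\colon M\to\RR^m$ has exactly one large fiber $\Phi^{-1}(y_\Phi)$.
\item The quasi-state of Theorem~\textup{\ref{mthm=qs}} satisfies $\zeta(u\circ\Phi)=u(y_\Phi)$ for every such $\Phi$ and every $u\in C^\infty(\RR^m)$.
\end{enumerate}
\end{mthm}

\subsection{Strategy of the proofs}\label{subsec=strategy}

We first prove an axiomatized theorem (Theorem~\ref{thm=axiom}), which turns a functional with five properties into a quasi-state. Two of these properties follow at once from standard facts on spectral invariants. The other three are as follows.

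The first is a maximum formula for disjointly supported functions (Proposition~\ref{prop=max}). Formulas of this kind were proved, under hypotheses on the supports, by Humili\`ere--Le Roux--Seyfaddini \cite{HLS} and Tanny \cite{Tan}. Our proof is the Mayer--Vietoris argument of Varolgunes \cite{Var}, specialized to disjoint supports. We claim no novelty for it.

The second is Theorem~\ref{mthm=bounded}. In dimension four, a regular fiber of $\Phi\colon M\to\RR^2$ is a union of tori. Since $\Gamma$ contains no copy of $\ZZ^2$, each lift of such a torus to a suitable finite cover is displaceable. Together with the maximum formula, this yields a large fiber by a covering argument. That argument is related to the centerpoint theorems of Gromov \cite{Gro10} and of Dickstein--Ganor--Polterovich--Zapolsky \cite{DGPZ}. The new point is that discarding the regular fibers reduces the number of colors needed for the plane from three to two.

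The third property rules out a tie at the threshold $\frac12$ (Proposition~\ref{prop=tie}), and it gives the uniqueness of the large fiber. Its proof uses the bounded primitive of $\omega$ on $\BB$ \cite{Gro91}. Polterovich \cite{Pol} used such primitives earlier to estimate symplectic actions.

\subsection{Notation and conventions}

\begin{enumerate}[label=\textup{(\arabic*)}]
\item Symplectic manifolds are connected, and $\NN=\{1,2,\dots\}$.
\item Homology and Floer homology have rational coefficients. Floer complexes are generated by contractible orbits.
\item Hamiltonians are not normalized. The Hamiltonian vector field is given by $\omega(X_H,\cdot)=-dH$.
\item A map $\psi$ \emph{displaces} a compact set $K$ if $\psi(K)\cap K=\emptyset$. We call $K$ \emph{displaceable} if some compactly supported Hamiltonian diffeomorphism displaces it.
\item Points outside the image of a map count as regular values.
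\end{enumerate}

\section{Applications of the quasi-state and organization of the paper}

\subsection{Applications to symplectic intersections}

Entov and Polterovich \cite{EP06} proved that an involutive map has a fiber that no Hamiltonian diffeomorphism displaces. On a fake projective plane, Theorem~\ref{mthm=fiber} immediately gives more.

\begin{cor}[rigidity under all symplectomorphisms]\label{cor=rigid}
Let $(M,\omega)$ be a fake projective plane. One can choose a fiber $K_\Phi$ of each involutive map $\Phi$ so that $K_\Phi\cap\psi(K_\Psi)\neq\emptyset$ for all involutive maps $\Phi,\Psi$ and all symplectomorphisms $\psi$.
\end{cor}

The vanishing property also extends beyond displaceable sets. The next statement applies, for example, to every embedded ball and to tubular neighborhoods of embedded tori.

\begin{cor}[vanishing on domains with abelian fundamental group]\label{cor=abelian}
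Let $W$ be a compact connected codimension zero submanifold of a fake projective plane $M$. Assume that $\pi_1(W)\to\pi_1(M)$ has abelian image. Then $\zeta(F)=0$ for every continuous function $F$ supported in the interior of $W$.
\end{cor}

\begin{rem}[limits of the method]\label{rem=torus}
Corollary~\ref{cor=rigid} fails on the standard four-torus, since a translation displaces every fiber of a linear Lagrangian fibration. A nonlinear quasi-state on that torus would therefore be of a different kind. We also do not know whether $\zeta$ satisfies the Poisson bracket inequality, or whether it depends on $\UU$.
\end{rem}

\subsection{Organization of the paper}

Section~\ref{sec=prelim} collects the facts that we quote. Section~\ref{sec=recipe} contains the axiomatized theorem. We prove the maximum formula in Section~\ref{sec=max} and Theorem~\ref{mthm=bounded} in Section~\ref{sec=bounded}. In Section~\ref{sec=tie} we exclude ties, and then deduce Theorems~\ref{mthm=qs} and~\ref{mthm=fiber} and Corollary~\ref{cor=abelian}.

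\section{Preliminaries}\label{sec=prelim}

\subsection{Spectral invariants}\label{subsec=spectral}

Let $(M,\omega)$ be a closed symplectic manifold of dimension $2n$ with $\pi_2(M)=0$, and let $H\in C^\infty(S^1\times M)$. The \emph{action} of a contractible loop $x$ is
\[
\AAA_H(x)=\int_0^1H_t(x(t))\,dt-\int_{\bar x}\omega,
\]
where $\bar x$ is any disk bounded by $x$. The \emph{spectrum} $\Spec(H)$ is the set of actions of the contractible $1$-periodic orbits of $H$.

For nondegenerate $H$, these orbits generate the $\ZZ$-graded Floer complex $\CF(H)$, whose differential strictly lowers the action. Its homology is identified with $\HHH_*(M;\QQ)$, compatibly with continuation maps. We refer to \cite{Sal} for the construction. Let $\HF^{<t}(H)$ be the homology of the subcomplex spanned by the orbits of action less than $t$. For $0\neq a\in\HHH_*(M;\QQ)$, set
\[
c(a,H)=\inf\{t\mid a\text{ lies in the image of }\HF^{<t}(H)\to\HHH_*(M;\QQ)\}.
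\]
This number is unchanged when $a$ is rescaled, and it extends by continuity to all $H$.

\begin{prop}[standard properties of spectral invariants]\label{prop=spectral}
The following hold. In \textup{(3)--(6)}, the Hamiltonians are autonomous.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $c(a,0)=0$ and $\min(H-G)\leq c(a,H)-c(a,G)\leq\max(H-G)$.
\item $c(a,H)\in\Spec(H)$, and $\Spec(H)$ has empty interior in $\RR$.
\item If $H$ and $G$ commute, then $c(a,H+G)\leq c(a,H)+c([M],G)$.
\item If $a$ has degree $d$, then
\[
c(a,H)=-\inf\{c(b,-H)\mid b\in\HHH_{2n-d}(M;\QQ),\ a\cdot b\neq0\},
\]
where $a\cdot b$ is the intersection number.
\item $c(\psi_*a,H\circ\psi^{-1})=c(a,H)$ for every symplectomorphism $\psi$.
\item If a compact set $K$ is displaceable, then $c([M],H)$ is bounded above over all $H$ supported in $K$.
\end{enumerate}
\end{prop}

For (1), (2), (3) and (5), see Schwarz \cite{Sch}. Item (4) is Poincar\'e duality \cite{EP03,UshD}, and (6) is the energy-capacity inequality \cite{Sch,UshE}. For a fake projective plane, (4) gives
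\begin{equation}\label{eq=odd}
c(-H)=-c(H).
\end{equation}
The assumption $b_2(M)=1$ enters our proofs only through \eqref{eq=odd} and through the fact that symplectomorphisms preserve the line $\QQ\alpha$.

\begin{lem}[finite covers]\label{lem=cover}
Let $p\colon M'\to M$ be a connected finite cover, equipped with $p^*\omega$. Then $c([M],H)\leq c([M'],H\circ p)$.
\end{lem}

\begin{proof}
By continuity we may assume that $H$ is nondegenerate. Pull the Floer data back to $M'$. A Floer or continuation cylinder with contractible ends has a unique lift starting at a given lift of its first end. Hence $x\mapsto p\circ x$ defines a chain map $\CF(H\circ p)\to\CF(H)$ that preserves actions and commutes with continuation maps. For a small Morse function, it is the push-forward of Morse chains. It therefore sends the class $[M']$ to $\deg(p)[M]$, and the inequality follows.
\end{proof}

\subsection{Complex hyperbolic surfaces}

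We use the Siegel model
\[
\BB=\{(\xi,w)\in\CC^2\mid \varrho>0\},\qquad \varrho=\operatorname{Im}\xi-|w|^2 .
\]
Up to a positive constant, which plays no role, the K\"ahler form is $-i\partial\bar\partial\log\varrho=d\lambda$, where
\begin{equation}\label{eq=lambda}
\lambda=\operatorname{Re}(i\partial\log\varrho)=\frac{1}{\varrho}\Bigl(\frac12\,d\operatorname{Re}\xi+\operatorname{Im}(\bar w\,dw)\Bigr).
\end{equation}
The Heisenberg translations and the dilations generate a transitive group of holomorphic isometries of $\BB$. They multiply $\varrho$ by constants, so they preserve $\lambda$. Thus $\lambda$ has constant norm $\|\lambda\|$. By lifting a loop to $\BB$ and applying Stokes' theorem, we obtain
\begin{equation}\label{eq=isoperimetric}
\Bigl|\int_{\bar x}\omega\Bigr|\leq\|\lambda\|\cdot\operatorname{length}(x)
\end{equation}
for every contractible loop $x$ in $\BB/\Gamma$.

Let $\Gamma<\mathrm{PU}(2,1)$ be a torsion-free cocompact lattice. We recall three classical facts. The group $\Gamma$ is residually finite, being finitely generated and linear. The centralizer of each nontrivial element is infinite cyclic, because $\BB/\Gamma$ is closed and negatively curved. Finally, each nontrivial element is loxodromic, that is, conjugate in $\mathrm{PU}(2,1)$ to
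\begin{equation}\label{eq=loxo}
(\xi,w)\mapsto(e^{\ell}\xi,\,e^{\ell/2+i\theta}w)\qquad(\ell>0,\ \theta\in\RR).
\end{equation}

\section{General recipe for constructing symplectic quasi-states}\label{sec=recipe}

\subsection{The axiomatized theorem}

\begin{setting}\label{setting=z}
Let $(M,\omega)$ be a closed symplectic manifold of positive dimension, and let $z\colon C^\infty(M)\to\RR$ satisfy the following conditions.
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item $\min(H-G)\leq z(H)-z(G)\leq\max(H-G)$.
\item $z(-H)=-z(H)$.
\item If $H_1,H_2\geq0$ have disjoint supports, then $z(H_1+H_2)=\max\{z(H_1),z(H_2)\}$.
\item Let $\Phi\colon M\to\RR^2$ be involutive and let $Y$ be a finite set of regular values. Then there is an open set $D\supset Y$ such that $z(u\circ\Phi)+z(v\circ\Phi)=1$ for all $u,v\in C^\infty(\RR^2)$ with $u+v=1$ on $\Phi(M)\setminus D$.
\item For any disjoint compact sets $K_0,K_1\subset M$, there is a smooth function $H\colon M\to[0,1]$ with $H|_{K_0}=0$, $H|_{K_1}=1$ and $z(H)\neq\frac12$.
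\end{enumerate}
\end{setting}

By (A1) and (A2), the functional $z$ is monotone, $z(0)=0$, and $z(1-H)=1-z(H)$. We define large sets by Definition~\ref{defn=large}. The empty set is not large, and a compact set containing a large set is large.

\begin{thm}[axiomatized theorem]\label{thm=axiom}
In Setting~\textup{\ref{setting=z}}, the following hold.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Any two large sets intersect.
\item Every involutive map $\Phi\colon M\to\RR^m$ has exactly one large fiber $\Phi^{-1}(y_\Phi)$.
\item There is a symplectic quasi-state $\zeta$ such that $\zeta(u\circ\Phi)=u(y_\Phi)$ for every such $\Phi$ and every $u\in C^\infty(\RR^m)$.
\item Assume that $z$ is invariant under all symplectomorphisms. Then $\zeta$ is nonlinear and has properties \textup{(1)--(3)} of Theorem~\textup{\ref{mthm=qs}}.
\end{enumerate}
\end{thm}

\subsection{Existence of a large fiber}

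\begin{prop}\label{prop=pair}
In Setting~\textup{\ref{setting=z}}, every involutive map $\Phi\colon M\to\RR^2$ has a large fiber.
\end{prop}

\begin{proof}
Suppose that no fiber is large. For each $y\in\Phi(M)$, choose $H_y\colon M\to[0,1]$ that equals $1$ on $\Phi^{-1}(y)$ and satisfies $z(H_y)<\frac12$. Choose $\eta>0$ with $z(H_y)+\eta<\frac12$, and then an open neighborhood $V_y$ of $y$ such that $H_y>1-\eta$ on $\Phi^{-1}(V_y)$. If $h\colon\RR^2\to[0,1]$ is smooth and supported in $V_y$, then $h\circ\Phi\leq H_y+\eta$, so $z(h\circ\Phi)<\frac12$. By the Lebesgue number lemma, there is $\varepsilon>0$ such that
\begin{equation}\label{eq=small}
z(h\circ\Phi)<\tfrac12\quad\text{for all smooth }h\colon\RR^2\to[0,1]\text{ with }\operatorname{diam}\supp(h)\leq2\varepsilon .
\end{equation}
(If $\supp(h)$ misses $\Phi(M)$, then $z(h\circ\Phi)=0$.)

By Sard's theorem, we can translate the square grid of mesh $\varepsilon$ so that all of its vertices are regular values of $\Phi$. Let $Y$ be the finite set of vertices that lie in $\Phi(M)$, and let $D$ be given by (A4). We cover $\RR^2$ by three families of open sets:
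\begin{enumerate}[label=\textup{(\roman*)}]
\item disks centered at the vertices, so small that each one lies in $D$ or misses $\Phi(M)$;
\item for each edge, the open square that has this edge as a diagonal;
\item the open faces of the grid.
\end{enumerate}
The members of family (ii) are pairwise disjoint and have diameter at most $2\varepsilon$. The same holds for family (iii).

Take a smooth partition of unity subordinate to this locally finite cover. Let $u$ be the sum of its members belonging to (ii), and $v$ the sum of those belonging to (iii). Only finitely many of these members are nonzero on $\Phi(M)$. By (A3) and \eqref{eq=small},
\[
z(u\circ\Phi)<\tfrac12\qquad\text{and}\qquad z(v\circ\Phi)<\tfrac12 .
\]
On the other hand, $u+v=1$ on $\Phi(M)\setminus D$. This contradicts (A4).
\end{proof}

\subsection{Proof of the axiomatized theorem}

\begin{proof}[Proof of Theorem~\textup{\ref{thm=axiom}}]
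Suppose that $K_0$ and $K_1$ are disjoint large sets, and take $H$ as in (A5). Since $K_1$ is large, $z(H)\geq\frac12$. Since $K_0$ is large, $1-z(H)=z(1-H)\geq\frac12$. Thus $z(H)=\frac12$, a contradiction. This proves (1).

Let $F\in C^\infty(M)$. Proposition~\ref{prop=pair}, applied to $(F,0)$, shows that $F$ has a large level set. It is unique by (1). Define $\zeta(F)$ to be the value of $F$ on this level set. We then have:
\begin{equation}\label{eq=constant}
\text{if $F$ equals a constant $t$ on some large set, then $\zeta(F)=t$.}
\end{equation}
In particular, $\zeta(1)=1$ and $\zeta(F+t)=\zeta(F)+t$.

Suppose that $F\leq G$ and $\zeta(F)>\zeta(G)$. Then $\{F=\zeta(F)\}$ and $\{G=\zeta(G)\}$ are disjoint large sets, which is impossible. Hence $\zeta$ is monotone. It is therefore $1$-Lipschitz for the uniform norm, and it extends to a monotone functional on $C(M)$.

Let $F$ and $G$ commute. By Proposition~\ref{prop=pair}, both are constant on one and the same large set. So \eqref{eq=constant} gives
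\begin{equation}\label{eq=linear}
\zeta(sF+tG)=s\zeta(F)+t\zeta(G),\qquad\zeta(FG)=\zeta(F)\zeta(G)
\end{equation}
for all $s,t\in\RR$. Thus $\zeta$ is a symplectic quasi-state.

Now let $\Phi=(F_1,\dots,F_m)$ be involutive, and set $y_\Phi=(\zeta(F_1),\dots,\zeta(F_m))$. By \eqref{eq=linear}, the function $E=\sum_i(F_i-\zeta(F_i))^2$ satisfies $\zeta(E)=0$. Hence $\Phi^{-1}(y_\Phi)=E^{-1}(0)$ is large. Together with (1) and \eqref{eq=constant}, this proves (2) and (3).

Finally, assume that $z$ is invariant. Then symplectomorphisms preserve the class of large sets, so $\zeta$ is invariant. By (1), a compact set displaced by a symplectomorphism is not large. Every nonzero level set of $F$ lies in $\supp(F)$, so $\zeta(F)=0$ when $F$ is smooth and $\supp(F)$ is displaced. The same follows for continuous $F$ by uniform approximation with smooth functions supported in $\supp(F)$.

Take a finite partition of unity $1=\sum_if_i$ whose members have displaceable supports. Then $\sum_i\zeta(f_i)=0$ while $\zeta(1)=1$. Hence $\zeta$ is nonlinear, and (4) is proved.
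\end{proof}

\section{The maximum formula for disjointly supported functions}\label{sec=max}

\begin{prop}[maximum formula]\label{prop=max}
Let $(M,\omega)$ be a closed symplectic manifold with $\pi_2(M)=0$, and let $0\neq a\in\HHH_*(M;\QQ)$. If $H_1,H_2\in C^\infty(M)$ are nonnegative and have disjoint supports, then
\[
c(a,H_1+H_2)=\max\{c(a,H_1),c(a,H_2)\}.
\]
\end{prop}

\begin{proof}
The inequality $\geq$ follows from monotonicity. We prove the converse in three steps.

\smallskip\noindent\emph{Step 1: perturbation.}
Choose smooth functions $\chi_1,\chi_2\geq0$ such that the open sets $U_i=\{\chi_i>0\}$ contain $\supp(H_i)$ and have disjoint closures. Choose a Morse function $f$ with no critical point on $\partial U_1\cup\partial U_2$. We take $f$ so $C^2$-small that its $1$-periodic orbits are its critical points, that these orbits are nondegenerate, and that $\max|X_f|<\operatorname{dist}(\overline U_1,\overline U_2)$. Set
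\[
P_i=H_i+\chi_i\cdot(\varepsilon+g_i),
\]
where $\varepsilon>0$ is small and $g_i\in C^\infty(S^1\times M)$ satisfies $|g_i|<\varepsilon$. Then $P_i>0$ on $U_i$, while $P_i$ and $dP_i$ vanish outside $U_i$.

A $1$-periodic orbit of $f+P_i$ that misses $U_i$ is a critical point of $f$ outside $\overline U_i$, so it is nondegenerate. Along every other orbit, $g_i$ provides arbitrary perturbations on some open set. Thus, for generic $g_i$, the Hamiltonian $f+P_i$ is nondegenerate. We also arrange that
\begin{equation}\label{eq=generic}
\text{at each critical point of $f$ in $U_i$, we have $d(P_i)_t\neq0$ for some $t$.}
\end{equation}

For $\sigma\in[0,1]^2$, put $G_\sigma=f+\sigma_1P_1+\sigma_2P_2$. By the bound on $|X_f|$, no $1$-periodic orbit of $G_\sigma$ meets both $\overline U_1$ and $\overline U_2$. Let $N_0$ be the set of critical points of $f$ outside $U_1\cup U_2$. For $i=1,2$, let $N_i$ be the set of critical points of $f$ in $U_i$, and let $O_i$ be the set of contractible $1$-periodic orbits of $f+P_i$ that meet $U_i$. At the four corners of the square, the Hamiltonians are nondegenerate and the Floer complexes have the following bases:
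\[
\begin{array}{c|c|c|c}
G_{11}&G_{10}&G_{01}&G_{00}\\ \hline
N_0\sqcup O_1\sqcup O_2& N_0\sqcup O_1\sqcup N_2& N_0\sqcup N_1\sqcup O_2& N_0\sqcup N_1\sqcup N_2 .
\end{array}
\]
An element that occurs in several columns has the same action in each of them.

\smallskip\noindent\emph{Step 2: the square of continuation maps.}
Consider paths $\sigma(s)$ in $[0,1]^2$ that are constant for large $|s|$ and whose coordinates are nonincreasing. The four edges of the square give continuation maps
\[
\CF(G_{11})\xrightarrow{\ \psi_1\ }\CF(G_{10})\xrightarrow{\ \varphi_1\ }\CF(G_{00}),\qquad
\CF(G_{11})\xrightarrow{\ \psi_2\ }\CF(G_{01})\xrightarrow{\ \varphi_2\ }\CF(G_{00}).
\]
A one-parameter family of such paths from $(1,1)$ to $(0,0)$, breaking at the two other corners, gives a chain homotopy $\kappa$ between $\varphi_1\psi_1$ and $\varphi_2\psi_2$. A continuation solution $\gamma$ from $x_-$ to $x_+$ satisfies the energy identity
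\begin{equation}\label{eq=energy}
\AAA(x_-)-\AAA(x_+)=\iint\bigl(|\partial_s\gamma|^2-(\partial_sG_{\sigma(s)})(\gamma)\bigr)\,ds\,dt\geq0,
\end{equation}
where each action is taken for the Hamiltonian at that end.

Solutions with $\partial_s\gamma\not\equiv0$ are cut out transversally for generic domain-dependent almost complex structures. By \eqref{eq=energy}, they strictly lower the action.

Consider a solution $\gamma(s,t)=x(t)$ that does not depend on $s$, and suppose that $\sigma_i$ varies along the path. We claim that $x$ misses $U_i$. Otherwise $x$ is an orbit of $f+\sigma_iP_i$ for two different values of $\sigma_i$. Then $dP_i$ vanishes along $x$, and $x$ is a critical point of $f$ in $U_i$. This contradicts \eqref{eq=generic}.

By the description of the orbits in Step 1, the loop $x$ misses $\overline U_i$ as well. So the Hamiltonian is independent of $s$ near $x$, and $\gamma$ is a trivial cylinder. It preserves the action and has index zero. It is regular for every choice of almost complex structures, because the linearized energy identity shows that the linearized operator is injective. Hence it contributes $\pm1$ to the continuation map along an edge. It contributes nothing to $\kappa$, which counts solutions of index $-1$.

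Consequently $\kappa$ strictly lowers the action. The action-preserving parts of the other four maps are, up to signs, the following:
\[
\begin{array}{ll}
\psi_1:\text{ the identity on }N_0\sqcup O_1,&\qquad \varphi_1:\text{ the identity on }N_0\sqcup N_2,\\
\psi_2:\text{ the identity on }N_0\sqcup O_2,&\qquad \varphi_2:\text{ the identity on }N_0\sqcup N_1,
\end{array}
\]
and they vanish on the remaining basis elements.

\smallskip\noindent\emph{Step 3: exactness.}
Let $\mathcal T$ be the total complex of this homotopy commutative square, that is, the iterated mapping cone formed with $\psi_i$, $\varphi_i$ and $\kappa$. It is finite-dimensional and filtered by action. By Step 2, its associated graded complex is a direct sum of the following pieces:
\begin{itemize}
\item a complex $\QQ\to\QQ^2\to\QQ$ with all matrix entries $\pm1$, for each element of $N_0$;
\item an isomorphism $\QQ\to\QQ$, for each element of $N_1\sqcup N_2\sqcup O_1\sqcup O_2$.
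\end{itemize}
Each piece is acyclic. Therefore $\mathcal T^{<t}$ is acyclic for every $t$, and the sequence
\begin{equation}\label{eq=MV}
\HF^{<t}(G_{11})\xrightarrow{(\psi_1,\psi_2)}\HF^{<t}(G_{10})\oplus\HF^{<t}(G_{01})\xrightarrow{\varphi_1-\varphi_2}\HF^{<t}(G_{00})
\end{equation}
is exact.

Take $t>\max\{c(a,G_{10}),c(a,G_{01}),\max f\}$. Then $a$ is represented in both middle summands of \eqref{eq=MV}. Since $t>\max f$, we have $\HF^{<t}(G_{00})=\HHH_*(M;\QQ)$, so the two representatives have the same image $a$. By exactness, they come from a class in $\HF^{<t}(G_{11})$, and this class represents $a$. Hence
\[
c(a,G_{11})\leq\max\{c(a,G_{10}),c(a,G_{01}),\max f\}.
\]
Let $f$ and $\varepsilon$ tend to zero. Since $c(a,H_i)\geq0$, Proposition~\ref{prop=spectral}~(1) gives the desired inequality.
\end{proof}

\section{Bounded error for commuting flows and the proof of Theorem~\ref{mthm=bounded}}\label{sec=bounded}

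Throughout this section, $M=\BB/\Gamma$ is a fake projective plane.

\subsection{Displacement in cyclic covers}

\begin{lem}\label{lem=cylinder}
Let $Z<\Gamma$ be an infinite cyclic subgroup. Then every compact subset of $\BB/Z$ is displaceable.
\end{lem}

\begin{proof}
We may assume that $Z$ is generated by \eqref{eq=loxo}. Introduce the global coordinates
\[
q=\log\varrho,\qquad r=\frac{\operatorname{Re}\xi}{2\varrho},\qquad \eta=\frac{w}{\sqrt\varrho}
\]
on $\BB$, which range over $\RR\times\RR\times\CC$. By \eqref{eq=lambda},
\[
\lambda=dr+r\,dq+\operatorname{Im}(\bar\eta\,d\eta).
\]
The generator acts by $(q,r,\eta)\mapsto(q+\ell,r,e^{i\theta}\eta)$. Put $\eta'=e^{-i\theta q/\ell}\eta$ and $r'=r+\theta|\eta|^2/\ell$. Then
\[
\lambda=dr+r'\,dq+\operatorname{Im}(\bar\eta'\,d\eta'),
\]
and the generator acts by $(q,r',\eta')\mapsto(q+\ell,r',\eta')$. Thus $\BB/Z$ is symplectomorphic to the product $T^*(\RR/\ell\ZZ)\times\CC$. A long translation of the factor $\CC$ displaces any given compact set. Its Hamiltonian can be cut off outside a larger compact set.
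\end{proof}

\subsection{Domains with abelian fundamental group}

\begin{prop}[uniform bound]\label{prop=negligible}
Let $W\subset M$ be a compact connected codimension zero submanifold such that $\pi_1(W)\to\Gamma$ has abelian image. Then there is a constant $C_W$ such that $c([M],H)\leq C_W$ for every $H\in C^\infty(M)$ supported in $W$.
\end{prop}

\begin{proof}
The image of $\pi_1(W)$ lies in the centralizer $Z$ of some nontrivial element $g\in\Gamma$, and $Z$ is infinite cyclic. Hence $W$ lifts homeomorphically to a subset $\widehat W$ of $\BB/Z$. By Lemma~\ref{lem=cylinder}, a compactly supported Hamiltonian isotopy displaces $\widehat W$. Choose a closed metric ball $Q\subset\BB$ whose image $\widehat Q\subset\BB/Z$ contains both $\widehat W$ and the support of this isotopy in its interior.

We embed $\widehat Q$ in a finite cover of $M$ by the separability argument of Scott \cite{Sco} and Long \cite{Lon}. The set
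\[
S=\{h\in\Gamma\setminus Z\mid hQ\cap Q\neq\emptyset\}
\]
is finite, and $[h,g]\neq1$ for each $h\in S$. By residual finiteness, there is a homomorphism $\pi$ from $\Gamma$ to a finite group such that $\pi([h,g])\neq1$ for all $h\in S$. Let $\Gamma_1$ be the preimage of the centralizer of $\pi(g)$. It has finite index in $\Gamma$, it contains $Z$, and it is disjoint from $S$. Therefore the covering map $\BB/Z\to\BB/\Gamma_1$ is injective on $\widehat Q$. Transporting the isotopy, we find that the image $W_1$ of $\widehat W$ is displaceable in $\BB/\Gamma_1$.

Now put $M'=\BB/\ker\pi$. This is a finite regular cover $p\colon M'\to M$, and it also covers $\BB/\Gamma_1$. By lifting the isotopy, we see that the preimage of $W_1$ in $M'$ is displaceable. This preimage contains a component of $p^{-1}(W)$. Since $W$ is connected, the deck group permutes the components of $p^{-1}(W)$ transitively. Hence each of them is displaceable.

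Let $H$ be supported in $W$. Write $H\circ p=\sum_jH_j$, with one summand supported in each component of $p^{-1}(W)$. The summands commute. By Lemma~\ref{lem=cover} and Proposition~\ref{prop=spectral}~(3),
\[
c([M],H)\leq c([M'],H\circ p)\leq\sum_jc([M'],H_j).
\]
By Proposition~\ref{prop=spectral}~(6), the right-hand side has an upper bound that does not depend on $H$.
\end{proof}

\subsection{Proof of Theorem~\ref{mthm=bounded}}

\begin{proof}[Proof of Theorem~\textup{\ref{mthm=bounded}}]
Write $\Phi=(F,G)$. The set $\Phi^{-1}(Y)$ is a closed surface, possibly empty or disconnected. Since $F$ and $G$ commute, the vector fields $X_F$ and $X_G$ are tangent to it. They are linearly independent along it because $Y$ consists of regular values. Hence each component is a torus.

Choose pairwise disjoint closed tubular neighborhoods $W_1,\dots,W_l$ of these tori. Their fundamental groups are abelian, so we may set $C=\sum_iC_{W_i}$, using Proposition~\ref{prop=negligible}. Since $M$ is compact, there is an open set $D\supset Y$ such that $\Phi^{-1}(\overline D)$ lies in the interior of $\bigcup_iW_i$.

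Let $u$, $v$ and $\tau$ be as in the statement. The function $E=(u+v)\circ\Phi-\tau$ is supported in $\Phi^{-1}(\overline D)$. Write $E=\sum_iE_i$ with $E_i$ supported in $W_i$. Locally, each $E_i$ is a function of $\Phi$. So the $E_i$ commute with each other and with all functions of $\Phi$. Apply Proposition~\ref{prop=spectral}~(3) repeatedly, once with the functions $E_i$ and once with the functions $-E_i$. This gives
\[
c(u\circ\Phi)=c(\tau-v\circ\Phi+E)\sim_C c(\tau-v\circ\Phi).
\]
By \eqref{eq=odd}, the right-hand side equals $\tau-c(v\circ\Phi)$.
\end{proof}

\section{Exclusion of ties and the proofs of Theorems~\ref{mthm=qs} and~\ref{mthm=fiber}}\label{sec=tie}

We keep the fake projective plane $M$, and we define $z$ by \eqref{eq=limit}. The ultralimit exists because $|c(kH)|\leq k\max|H|$.

\subsection{Exclusion of ties}

\begin{prop}[no ties]\label{prop=tie}
For any disjoint compact sets $K_0,K_1\subset M$, there is a smooth function $H\colon M\to[0,1]$ with $H|_{K_0}=0$, $H|_{K_1}=1$ and $z(H)\neq\frac12$.
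\end{prop}

\begin{proof}
Choose a smooth function $F\colon M\to[0,1]$ with $F|_{K_0}=0$ and $F|_{K_1}=1$. For $j=1,2,3$, let $\beta_j\colon\RR\to[0,1]$ be a smooth function that equals $0$ on $(-\infty,\frac{2j-1}{7}]$ and $1$ on $[\frac{2j}{7},\infty)$. Put $f_j=\beta_j\circ F$, so that $f_1\geq f_2\geq f_3$. Set
\[
L=\|\lambda\|\cdot\max_M\bigl(|X_{f_1}|+|X_{f_3}|\bigr),
\]
and fix $\delta>0$ with $\delta(1+L)<\frac14$. For $s\in[0,\delta]$, define
\[
H_s=sf_1+(1-\delta)f_2+(\delta-s)f_3 .
\]
Each $H_s$ takes values in $[0,1]$, vanishes on $K_0$, and equals $1$ on $K_1$. The family is nondecreasing in $s$. We show that $z(H_0)$ and $z(H_\delta)$ cannot both equal $\frac12$.

First we locate the spectrum. Let $k\in\NN$, and let $x$ be a contractible $1$-periodic orbit of $kH_s$. It lies in a level set $\{F=t\}$, and at least one of the following cases occurs.
\begin{enumerate}[label=\textup{(\roman*)}]
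\item $t<\frac37$. Then $H_s=sf_1$ near $x$. By \eqref{eq=isoperimetric},
\[
|\AAA_{kH_s}(x)|\leq k\delta(1+L)<k/4.
\]
\item $t>\frac47$. Then $H_s=1-(\delta-s)(1-f_3)$ near $x$, and likewise
\[
|\AAA_{kH_s}(x)-k|<k/4.
\]
\item $\frac27<t<\frac57$. Then $H_s=s+(1-\delta)f_2$ near $x$. So $\AAA_{kH_s}(x)-ks$ lies in the set $\Sigma_k=\Spec(k(1-\delta)f_2)$, which does not depend on $s$.
\end{enumerate}
Consequently,
\begin{equation}\label{eq=window}
\Spec(kH_s)\cap[k/4,\,3k/4]\subset ks+\Sigma_k .
\end{equation}

Suppose now that $z(H_0)=z(H_\delta)=\frac12$. Then there is $k\in\NN$ such that
\begin{equation}\label{eq=close}
|c(kH_0)-k/2|<k\delta/2\qquad\text{and}\qquad|c(kH_\delta)-k/2|<k\delta/2 .
\end{equation}
By monotonicity, $c(kH_s)\in[k/4,3k/4]$ for every $s\in[0,\delta]$. By Proposition~\ref{prop=spectral}~(2) and \eqref{eq=window}, the continuous function $s\mapsto c(kH_s)-ks$ takes its values in $\Sigma_k$. This set has empty interior, so the function is constant. Thus $c(kH_\delta)-c(kH_0)=k\delta$, which contradicts \eqref{eq=close}.
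\end{proof}

\subsection{Proofs of the main results and of the application}

\begin{proof}[Proofs of Theorems~\textup{\ref{mthm=qs}} and~\textup{\ref{mthm=fiber}}]
We check that $z$ satisfies Setting~\ref{setting=z}. Conditions (A1), (A2) and (A3) follow from Proposition~\ref{prop=spectral}~(1), from \eqref{eq=odd}, and from Proposition~\ref{prop=max}, respectively, on passing to the limit \eqref{eq=limit}. For (A4), apply Theorem~\ref{mthm=bounded} to $ku$, $kv$ and $\tau=k$. This gives
\[
c(k\,u\circ\Phi)+c(k\,v\circ\Phi)\sim_Ck
\]
with $C$ independent of $k$. Now divide by $k$ and take the limit along $\UU$. Condition (A5) is Proposition~\ref{prop=tie}.

Every symplectomorphism sends $\alpha$ to a nonzero multiple of itself. By Proposition~\ref{prop=spectral}~(5), the functional $z$ is invariant under all symplectomorphisms, and hence so is the class of large sets. The remaining assertions of both theorems follow from Theorem~\ref{thm=axiom}.
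\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor=abelian}}]
By uniform approximation, we may assume that $F$ is smooth. Choose a smooth function $H\colon M\to[0,1]$ that is supported in $W$ and equals $1$ on $\supp(F)$. By Proposition~\ref{prop=spectral}~(3) and Proposition~\ref{prop=negligible},
\[
c(kH)\leq c(0)+c([M],kH)\leq C_W
\]
for every $k\in\NN$. Hence $z(H)\leq0$, and $\supp(F)$ is not large. The large level set of $F$ is therefore the zero level, that is, $\zeta(F)=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aar} J.~F. Aarnes, \emph{Quasi-states and quasi-measures}, Adv. Math. \textbf{86} (1991).

\bibitem{CS} D.~I. Cartwright and T.~Steger, \emph{Enumeration of the 50 fake projective planes}, C. R. Math. Acad. Sci. Paris \textbf{348} (2010).

\bibitem{Dic} A.~Dickstein, \emph{Quantitative thick-fiber property}, arXiv:2611.31071.

\bibitem{DGPZ} A.~Dickstein, Y.~Ganor, L.~Polterovich and F.~Zapolsky, \emph{Symplectic topology and ideal-valued measures}, Selecta Math. (N.S.) \textbf{30} (2024).

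\bibitem{DZ} A.~Dickstein and F.~Zapolsky, \emph{Constraints on symplectic quasi-states}, preprint (2024).

\bibitem{EP03} M.~Entov and L.~Polterovich, \emph{Calabi quasimorphism and quantum homology}, Int. Math. Res. Not. (2003), no.~30.

\bibitem{EP06} M.~Entov and L.~Polterovich, \emph{Quasi-states and symplectic intersections}, Comment. Math. Helv. \textbf{81} (2006).

\bibitem{EP08} M.~Entov and L.~Polterovich, \emph{Symplectic quasi-states and semi-simplicity of quantum homology}, in: Toric topology, Contemp. Math. \textbf{460}, Amer. Math. Soc., 2008.

\bibitem{Gro91} M.~Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. \textbf{33} (1991).

\bibitem{Gro10} M.~Gromov, \emph{Singularities, expanders and topology of maps. Part 2}, Geom. Funct. Anal. \textbf{20} (2010).

\bibitem{HLS} V.~Humili\`ere, F.~Le~Roux and S.~Seyfaddini, \emph{Towards a dynamical interpretation of Hamiltonian spectral invariants on surfaces}, Geom. Topol. \textbf{20} (2016).

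\bibitem{KKMMM} M.~Kawasaki, M.~Kimura, S.~Maruyama, T.~Matsushita and M.~Mimura, \emph{Flux homomorphism and bilinear form constructed from Shelukhin's quasimorphism}, arXiv:2503.10283.

\bibitem{Lon} D.~D. Long, \emph{Immersions and embeddings of totally geodesic surfaces}, Bull. London Math. Soc. \textbf{19} (1987).

\bibitem{Mum} D.~Mumford, \emph{An algebraic surface with $K$ ample, $(K^2)=9$, $p_g=q=0$}, Amer. J. Math. \textbf{101} (1979).

\bibitem{Pol} L.~Polterovich, \emph{Growth of maps, distortion in groups and symplectic geometry}, Invent. Math. \textbf{150} (2002).

\bibitem{PR} L.~Polterovich and D.~Rosen, \emph{Function theory on symplectic manifolds}, CRM Monograph Series \textbf{34}, Amer. Math. Soc., 2014.

\bibitem{PY} G.~Prasad and S.-K. Yeung, \emph{Fake projective planes}, Invent. Math. \textbf{168} (2007).

\bibitem{Sal} D.~Salamon, \emph{Lectures on Floer homology}, in: Symplectic geometry and topology, IAS/Park City Math. Ser. \textbf{7}, Amer. Math. Soc., 1999.

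\bibitem{Sch} M.~Schwarz, \emph{On the action spectrum for closed symplectically aspherical manifolds}, Pacific J. Math. \textbf{193} (2000).

\bibitem{Sco} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. (2) \textbf{17} (1978).

\bibitem{She} E.~Shelukhin, \emph{The action homomorphism, quasimorphisms and moment maps on the space of compatible almost complex structures}, Comment. Math. Helv. \textbf{89} (2014).

\bibitem{Tan} S.~Tanny, \emph{A max inequality for spectral invariants of disjointly supported Hamiltonians}, J. Symplectic Geom. \textbf{20} (2022).

\bibitem{UshD} M.~Usher, \emph{Duality in filtered Floer--Novikov complexes}, J. Topol. Anal. \textbf{2} (2010).

\bibitem{UshE} M.~Usher, \emph{The sharp energy-capacity inequality}, Commun. Contemp. Math. \textbf{12} (2010).

\bibitem{Var} U.~Varolgunes, \emph{Mayer--Vietoris property for relative symplectic cohomology}, Geom. Topol. \textbf{25} (2021).

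\bibitem{Yau} S.-T. Yau, \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. U.S.A. \textbf{74} (1977).

\end{thebibliography}

\end{document}
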